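\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\av}{\mathrm{av}}
\newcommand{\tp}{\operatorname{top}}

\title{Steepness of the planetary Birkhoff normal form}
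\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\footnotesize
We prove that the Birkhoff normal form of the spatial planetary problem is steep, for any number of planets, any masses, and all semi--major axes outside a proper analytic subset. As an application, near circular coplanar motions and away from mean--motion resonances, all the planetary actions are stable over exponentially long times, uniformly in the size of the masses. After removing a further small set of semi--major axes, the time is doubly exponential. Exponential stability of all the actions was obtained by G.~Pinzari for the planar three--body problem; the spatial case and the case of more planets were left open. No Birkhoff invariant beyond the first order is computed: steepness is deduced from the singularity of the secular function at a collision of two orbits.

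\smallskip\noindent{\bf Keywords:} planetary many--body problem, Birkhoff normal form, steepness, Nekhoroshev theory, Milnor number, monodromy.

\smallskip\noindent{\bf MSC numbers:} 70F10, 70F15, 37J25, 37J40, 70K45.
\end{abstract}

\tableofcontents

\section{Introduction and results}

\noindent{\bf\large 1.1}
Consider a star of mass $\bar m_0$ and $n\ge2$ planets of masses $\mu\bar m_1,\dots,\mu\bar m_n$, where the $\bar m_i>0$ are fixed and $\mu$ is small. In heliocentric variables $y^{(i)},x^{(i)}\in\R^3$ the Hamiltonian is
\[
H=\sum_{i=1}^n\Big(\frac{|y^{(i)}|^2}{2m_i}-\frac{m_iM_i}{|x^{(i)}|}\Big)
+\mu\sum_{i<j}\Big(\frac{y^{(i)}\cdot y^{(j)}}{\bar m_0}-\frac{\bar m_i\bar m_j}{|x^{(i)}-x^{(j)}|}\Big),
\]
with $M_i=\bar m_0+\mu\bar m_i$ and $m_i=\bar m_0\bar m_i/M_i$. By a choice of the frame, the total angular momentum of any given motion is vertical. Near the circular, coplanar, prograde motions, the invariant manifold defined by this condition carries symplectic coordinates $(\La,\lambda,z)$ in which
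\begin{equation}\label{ham}
H=h(\La)+\mu f(\La,\lambda,z),\qquad h=-\sum_{i=1}^n\frac{M_i^2m_i^3}{2\La_i^2}
\end{equation}
(see \cite{CP11b} and \S\ref{sec:red}). Here $\lambda\in\mathbb T^n$ and $z=(w,\bar w)$, with $w\in\C^d$ and $d:=2n-1$. The norm $|z|$ is comparable to the largest eccentricity or inclination. Up to $O(\mu)$, the semi--major axes are $a_i:=\La_i^2/(\bar m_0\bar m_i^2)$. We let $\La$ vary in
\[
\cA:=\{\La\in\R_+^n:\ a_1<\dots<a_n\}.
\]

Let $f_\av$ be the $\lambda$--average of $f$ at $\mu=0$. It is \emph{rotation invariant}: its Taylor series contains only monomials $w^\beta\bar w^{\beta'}$ with $|\beta|=|\beta'|$. Let $\Omega(\La)\in\R^d$ be the eigenvalues of its quadratic part. If
\begin{equation}\label{nonres}
k\cdot\Omega(\La)\ne0\qquad\text{for all }k\in\Z^d\text{ with }\textstyle\sum_jk_j=0,\quad0<|k|\le2m,
\end{equation}
then Birkhoff's procedure gives a symplectic map $\phi$ of the $z$ variables such that
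\[
f_\av\circ\phi=N_m(\La,J)+O(|z|^{2m+2}),\qquad J_j:=w_j\bar w_j,
\]
where $N_m$ is a polynomial of degree $m$ in $J$. Herman's resonance $\sum_j\Omega_j\equiv0$ does not violate \eqref{nonres}. We order the $\Omega_j$ increasingly, use generating functions of zero average, and call
\[
\cJ_j(\La,z):=J_j\circ\phi^{-1}
\]
the \emph{secular actions}. Up to $O(|z|^4)$, they are the squared amplitudes of the Laplace--Lagrange modes. This normal form was constructed by Chierchia and Pinzari \cite{CP11b}, in their proof of Arnold's theorem on planetary motions \cite{A63,F04}.

Nekhoroshev \cite{N77} proved that $\La$ is stable over exponentially long times, using only the concavity of $h$. For the secular actions, stability over polynomially long times was obtained in \cite{CP11c}. Exponential times were reached in one case.

\begin{theorem}[Pinzari, {\cite[Theorem B]{P13}}]\label{pin}
Consider the planar three--body problem, with $a_1/a_2$ small and eccentricities of small size $\e$. Under suitable relations between $\mu$ and $\e$, and away from mean--motion resonances of order $O(\log\e^{-1})$, all the actions are stable for times $\delta^{-1}\exp(\delta^{-\bar a})$. Here $\delta$ is proportional to $\mu^{\bar d}\e$, and $\bar a,\bar d$ are positive constants.
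\end{theorem}

The proof checks Nekhoroshev's \emph{steepness} condition (inequality \eqref{steep} below) by means of the three--jet criterion, which is adequate for three degrees of freedom. The spatial three--body problem and the case $n>2$ are left open in \cite[\S1.3]{P13}. The difficulty is that the normal form is not quasi--convex, and that steepness is then generic only among jets whose order grows like $n^2$ \cite{N73}. Explicit criteria have since been extended \cite{SG13,B20,B24} and the general theory has been refined \cite{GCB16,BFN}. To our knowledge, however, steepness of the planetary normal form has not been established in any further case.

\bigskip\noindent{\bf\large 1.2}
We treat the spatial problem for every $n$. Recall that the \emph{Milnor number} of a power series $g(\eta)$ is $\nu(g):=\dim\C[[\eta]]/(\nabla g)$.

\begin{thmA}
For any $n\ge2$ and any masses $\bar m_0,\dots,\bar m_n$ there is an integer $r$ with the following property. For every $m\ge2r+1$ there is an open set $\cA_m\subset\cA$, whose complement lies in the zero set of a non--zero real--analytic function on $\cA$, on which \eqref{nonres} holds and
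\begin{equation}\label{milnor}
\nu\big((N_m(\La,\cdot)+q)|_W\big)\le r
\end{equation}
for every linear subspace $W\ne0$ of $\C^d$ and every polynomial $q$ of degree at most two.

In particular, for $\La\in\cA_m$, the function $N_m(\La,\cdot)$ is steep near $J=0$, with steepness indices at most $2r$. For small $\mu$, the same holds for $h+\mu N_m$ as a function of all the actions $(\La/\sqrt\mu,J)$. If $n=2$, only finitely many values of $a_1/a_2$ are excluded from $\cA_m$.
\end{thmA}

\begin{thmB}
Fix $n\ge2$, the masses $\bar m_i$ and any $b\ge1$. There is $m$ such that, for every compact $\cK\subset\cA_m$, one can find $\e_*,C_0,\kappa>0$ for which the following holds. Let $0<\e<\e_*$ and $0<\mu\le\e^2$, and consider any motion of the spatial $(1+n)$--body problem with $\La(0)\in\cK$ and $|z(0)|\le\e$.
\begin{itemize}
\item[\rm(i)] If
\begin{equation}\label{mm}
|k\cdot\nabla h(\La(0))|>\mu^{3/10}\qquad\text{for all }k\in\Z^n,\quad0<|k|\le C_0\log\mu^{-1},
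\end{equation}
then, for $1\le j\le 2n-1$,
\begin{equation}\label{stab}
|\La(t)-\La(0)|\le\mu^{2/3},\qquad|\cJ_j(t)-\cJ_j(0)|\le\e^2\big(\e^b+\mu^{1/6}\big)
\end{equation}
for all $|t|\le\mu^{-1}\exp(\e^{-b})$.
\item[\rm(ii)] There is a closed set $\mathcal R_{\mu,\e}\subset\cK$ of measure at most $\e^\kappa$ such that, if $\La(0)\notin\mathcal R_{\mu,\e}$, then \eqref{stab} holds for all
\[
|t|\le\mu^{-1}\exp\exp(\e^{-\kappa}).
\]
\end{itemize}
\end{thmB}

\medskip\noindent{\bf\large 1.3}
Some comments on these statements are in order.
\begin{itemize}
\item[--] Apart from $|z(0)|\le\e$, the hypotheses involve only the initial semi--major axes. Coplanar or circular initial data are allowed, so the planar problem is included. Condition \eqref{mm} removes a set of measure $O(\mu^{3/10}\log^n\mu^{-1})$. In (i), no secular resonance of order above $2m$ is removed.
\item[--] The number $\e$ is only an upper bound, so $\mu\le\e^2$ excludes no motion: if $|z(0)|<\sqrt\mu$, take $\e=\sqrt\mu$. On the other hand, $\mu$ may tend to zero with $\e$ fixed. In the proof of Theorem \ref{pin}, $\e$ has to be smaller than a power of $\mu$.
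\item[--] The $\cJ_j$ are $O(\e^2)$ by conservation of the angular momentum. The content of \eqref{stab} is that the secular modes exchange only a small fraction of this amount. For instability results away from circular coplanar motions, see \cite{CFG}.
\item[--] The proof gives no explicit value of $r$ and no explicit equation for $\cA\setminus\cA_m$. We do not discuss the other application made in \cite{P13}, to the measure of the Kolmogorov set, which was developed further in \cite{P18}.
\end{itemize}

The passage from Theorem A to Theorem B follows known lines. The link between steepness and isolated critical points is due to Ilyashenko \cite{I86} and Niederman \cite{Ni06}. The idea of applying Nekhoroshev's theory to $h+\mu N_m$ after averaging comes from \cite{P13}. The second exponential in (ii) is obtained by the device of Morbidelli and Giorgilli \cite{MG95}; see \cite{BFN} for the steep case. We need a version of Nekhoroshev's theorem that is uniform in $\mu$ and valid up to the hyperplanes $J_j=0$, so we prove one in \S\ref{sec:nek}. It uses Cartesian variables as in \cite{GFB98}, two time scales as in \cite{GM97}, and the resonance trap of \cite{N77,BN12}.

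\bigskip\noindent{\bf\large 1.4}
The new part of the paper is the proof of Theorem A. The Birkhoff invariants are algebraic functions of $\La$ and of two Laplace coefficients for each pair of planets, and these quantities are algebraically independent. It is therefore enough to prove \eqref{milnor} at one point with algebraically independent coordinates, in any algebraically closed field.

We use Puiseux series in the distance $\Delta$ between two orbits, and we give the Laplace coefficients of that pair the determination which is \emph{regular} at $\Delta=0$. The normal form $N$ then converges $\Delta$--adically at the scale $J\sim\Delta^2$, and beyond. Its derivative $\partial N$ in the direction of the \emph{singular} determination reduces, at that scale, to
\begin{equation}\label{Phi}
\Phi(y_1,\dots,y_d):=-\sum_{\beta\in\mathbb N^d\setminus0}\frac{(2|\beta|-1)!}{(\beta!)^2}\,y^\beta .
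\end{equation}
This is the constant term in $\xi$ of $\log\big(1+\sum_k(\xi_k+y_k/\xi_k)\big)$. A curve of critical points of $(N+q)|_W$ would force $\Phi$ to be algebraic along an algebraic curve. That is excluded by the following fact, proved in Appendix \ref{app:phi}.

\begin{proposition}\label{trans}
If $y_1,\dots,y_d\in s\,\C[[s]]$ are not all zero, then the field $\C(y_1,\dots,y_d,\Phi(y))$ has transcendence degree at least two over $\C$.
\end{proposition}

\section{The secular perturbation near a collision of two orbits}

\subsection{Partial reduction}\label{sec:red}

Let $e_i,\iota_i,\varpi_i,\theta_i$ be the eccentricity, the inclination and the longitudes of perihelion and node of the $i$th planet. Put
\[
u_i=\big(1-\sqrt{1-e_i^2}\big)^{1/2}e^{\ii\varpi_i},\qquad v_i=\big(\sqrt{1-e_i^2}\,(1-\cos\iota_i)\big)^{1/2}e^{\ii\theta_i},\qquad\zeta_i=(u_i,\bar u_i,v_i,\bar v_i).
\]
Then $(\La_i,\lambda_i,\sqrt{\La_i}\,\zeta_i)$ are the complex Poincar\'e variables. Barred variables are treated as independent ones. At $\mu=0$ we have $x^{(i)}=a_iX(\lambda_i,\zeta_i)$, where $X(\lambda,0)=(\cos\lambda,\sin\lambda,0)$. The Taylor coefficients of $X$ in $\zeta$ are trigonometric polynomials with algebraic coefficients. The angular momentum is vertical when
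\begin{equation}\label{leaf}
\sum_i\La_iv_i\,\big(1-u_i\bar u_i-\tfrac12v_i\bar v_i\big)^{1/2}=0
\end{equation}
and the conjugate equation hold. Set $L_i:=\La_1+\dots+\La_i$. We use the following version of the reduction of \cite{CP11b}.

\begin{lemma}\label{chart}
Near $\zeta=0$, the manifold \eqref{leaf} has a real--analytic, rotation equivariant parametrization $\zeta=\cZ(\La,z)$ whose Taylor coefficients lie in $\overline{\mathbb Q}[\La_i^{\pm1/2},L_i^{\pm1/2}]$. Together with a shift $\lambda\to\lambda+\varphi(\La,z)$, it puts the symplectic form into the form $d\La\wedge d\lambda+\ii\,d\bar w\wedge dw$.
\end{lemma}

\begin{proof}
Take as coordinates the $\sqrt{\La_i}\,u_i$ and the Jacobi coordinates of $v$, normalized with respect to $\sum\La_iv_i^2$. Solve \eqref{leaf} for the last of them, $L_n^{-1/2}\sum\La_iv_i$. For fixed $\La$ the induced two--form is standard at the origin, and Moser's proof of Darboux's theorem, with the radial primitive, makes it standard nearby. These operations are equivariant and keep the coefficients in the stated ring. When $\La$ varies, the radial Liouville form pulls back to the standard one plus $dS+\varphi\cdot d\La$, for some functions $S$ and $\varphi=O(|z|^2)$. The shift of $\lambda$ by $\varphi$ turns the last term into an exact one.
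\end{proof}

The last step applies to any $\La$--dependent symplectic map of $z$ which fixes the origin, and $\varphi$ involves only first derivatives in $\La$ of that map. We shall lift such maps without further comment.

\subsection{The Laplace coefficients as free parameters}

The indirect part of $f$ has zero average. Hence, with $\langle\cdot\rangle$ denoting the average over the angles,
\[
f_\av=-\sum_{i<j}\frac{\bar m_i\bar m_j}{a_j}\,\mathsf f\Big(\frac{a_i}{a_j};\zeta_i,\zeta_j\Big),\qquad
\mathsf f(\alpha;\zeta_1,\zeta_2):=\Big\langle\frac1{|\alpha X(\lambda_1,\zeta_1)-X(\lambda_2,\zeta_2)|}\Big\rangle .
\]
We recall some classical facts \cite[Chapters 6, 7]{MD}. Each Taylor coefficient of $\mathsf f$ in $\zeta$ is a finite combination, over $\overline{\mathbb Q}[\alpha]$, of Laplace coefficients $b_s^{(j)}(\alpha)$ with half--integer $s$. By their recurrence relations, these are all combinations over $\mathbb Q(\alpha)$ of $\mathbf K/\pi$ and $\mathbf E/\pi$, where $\mathbf K,\mathbf E$ are the complete elliptic integrals of modulus $\alpha$. Another basis of the same space is
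\begin{equation}\label{ab}
\begin{aligned}
\sa&:=\frac\alpha4b^{(1)}_{3/2}=\frac{(1+\alpha^2)\mathbf E-(1-\alpha^2)\mathbf K}{\pi(1-\alpha^2)^2},\\
\sfb&:=\frac\alpha4b^{(2)}_{3/2}=\frac{2(1-\alpha^2+\alpha^4)\mathbf E-(1-\alpha^2)(2-\alpha^2)\mathbf K}{\pi\alpha(1-\alpha^2)^2}.
\end{aligned}
\end{equation}
So there is a unique power series $F(\alpha,A,B;\zeta_1,\zeta_2)$ in $\zeta$, whose coefficients are linear forms in $(A,B)$ over $\overline{\mathbb Q}(\alpha)$, such that $\mathsf f=F(\alpha,\sa,\sfb;\cdot)$. Its quadratic part is the Laplace--Lagrange form
\begin{equation}\label{LL}
A\big(u_1\bar u_1+u_2\bar u_2-(v_1-v_2)(\bar v_1-\bar v_2)\big)-B(u_1\bar u_2+u_2\bar u_1).
\end{equation}
We have $-X(\lambda,u,v)=X(\lambda+\pi,-u,v)$, while $\sa$ is even and $\sfb$ is odd. Therefore
\begin{equation}\label{sign}
F\text{ is unchanged if }\alpha,\ B,\ u_1,\ \bar u_1\text{ change sign simultaneously.}
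\end{equation}
Now regard $(\La,A,B)=(\La_i,A_{ij},B_{ij})_{i<j}$ as free parameters and define
\begin{equation}\label{univ}
\cF(\La,A,B;z):=\sum_{i<j}F\Big(\frac{a_i}{a_j},A_{ij},B_{ij};\zeta_i,\zeta_j\Big)\Big|_{\zeta=\cZ(\La,z)} .
\end{equation}
This is the Taylor series of $f_\av$ when the parameters take the \emph{physical values}
\begin{equation}\label{phys}
(A_{ij},B_{ij})=-\frac{\bar m_i\bar m_j}{a_j}\,(\sa,\sfb)\Big(\frac{a_i}{a_j}\Big).
\end{equation}

The analytic continuations of the pair $(\sa,\sfb)$ in $\C\setminus\{0,\pm1\}$ span a two--dimensional space $\mathbb Y$. Its monodromy is that of Legendre's family of elliptic curves. It is a subgroup of finite index of $SL_2(\Z)$, and it is unipotent and non--trivial around $\alpha=1$. By Legendre's relation, evaluation at a generic $\alpha$ is an isomorphism $\mathbb Y\to\C^2$.

\begin{lemma}\label{indep}
Choose any non--zero $Y_{ij}\in\mathbb Y$, for $i<j$. The $n(n-1)$ components of the $Y_{ij}(a_i/a_j)$ are algebraically independent over $\C(a_1,\dots,a_n)$.
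\end{lemma}

\begin{proof}
Let $\mathsf G\subset\prod_{i<j}SL_2(\C)$ be the Zariski closure of the joint monodromy on $\{a_i\ne0,\ a_i\ne\pm a_j\}$. Moving $a_i$ alone shows that $\mathsf G$ projects onto the factor $(i,j)$. So the intersection of $\mathsf G$ with that factor is a normal subgroup of $SL_2(\C)$. A small loop around a generic point of $\{a_i=a_j\}$ gives a non--trivial unipotent element of this intersection. Hence $\mathsf G$ is the whole product. A polynomial relation among the $Y_{ij}$ persists under analytic continuation, so it holds on the $\mathsf G$--orbit of $(Y_{ij})$. This orbit is dense, so the relation is trivial.
\end{proof}

\subsection{An asymptotic formula}

Put $\alpha=1-\Delta$. There is a unique decomposition
\[
(\sa,\sfb)=(\sa^{\rm r},\sfb^{\rm r})\log\Delta+(\sa^{\rm s},\sfb^{\rm s})
\]
with the four functions on the right meromorphic at $\Delta=0$, and $(\sa^{\rm r},\sfb^{\rm r})\in\mathbb Y$. With $\rho=1-\alpha^2$, the coefficients of $\log\Delta$ in $\mathbf K$ and $\mathbf E$ are
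\[
-\tfrac12\big(1+\tfrac14\rho+\tfrac9{64}\rho^2+\cdots\big),\qquad-\tfrac12\big(\tfrac12\rho+\tfrac3{16}\rho^2+\tfrac{15}{128}\rho^3+\cdots\big).
\]
Inserting them in \eqref{ab} gives
\begin{equation}\label{five}
\sa^{\rm r}=\frac3{16\pi}\Big(1+\frac\Delta2\Big)+O(\Delta^2),\qquad\sfb^{\rm r}=5\,\sa^{\rm r}+O(\Delta^2).
\end{equation}
Let $\cO:=\C[[\Delta]]$, $\mathsf f^{\rm r}:=F(1-\Delta,\sa^{\rm r},\sfb^{\rm r};\cdot)$ and $\mathsf f^{\rm s}:=F(1-\Delta,\sa^{\rm s},\sfb^{\rm s};\cdot)$.

\begin{lemma}\label{coll}
The series $\mathsf f^{\rm r}(\zeta)$ and $\mathsf f^{\rm s}(\Delta\zeta)$ belong to $\cO[[\zeta]]$. Moreover,
\[
\mathsf f^{\rm s}(\Delta\zeta)\equiv{\rm const}-\frac1{2\pi}\sum_\pm\big\langle\log(1+\ell_h\pm\ii\ell_v)\big\rangle\pmod\Delta,
\]
where the average is over $\lambda$ and
\[
\ell_h=\frac{(\bar u_1-\bar u_2)e^{\ii\lambda}+(u_1-u_2)e^{-\ii\lambda}}{\sqrt2},\qquad
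\ell_v=\frac{(\bar v_1-\bar v_2)e^{\ii\lambda}-(v_1-v_2)e^{-\ii\lambda}}{\ii\sqrt2}.
\]
\end{lemma}

\begin{proof}
We extract the singularity as is done for crossing orbits (compare \cite{GT13}). Write $\lambda_2=\lambda$ and $\lambda_1=\lambda+\psi$. At $(\Delta,\zeta)=0$, the squared distance in the definition of $\mathsf f$ is $4\sin^2(\psi/2)$. By the analytic Morse lemma with parameters, near $\psi=0$ it can be written as $\delta+y^2$. Here $y$ is a new coordinate replacing $\psi$, and the minimum value $\delta(\lambda,\Delta,\zeta)$ is analytic. To first order, the radial and vertical separations of the two ellipses are $\Delta+\ell_h$ and $\ell_v$. Thus
\[
\delta=(\Delta+\ell_h)^2+\ell_v^2+O\big(|(\Delta,\zeta)|^3\big).
\]
For analytic $j$ and small fixed $y_0$, the integral $\int_{-y_0}^{y_0}j(y)(\delta+y^2)^{-1/2}dy$ has the form $-U\log\delta+U'$. The functions $U,U'$ are analytic in $\delta$ and in the parameters, and $U=j(0)$ at $\delta=0$; this follows by integrating the Taylor series of $j$ term by term. We take $j=d\psi/dy$. The other values of $\psi$ contribute an analytic function, which we include in $U'$. So
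\[
\mathsf f=\frac1{2\pi}\langle-U\log\delta+U'\rangle,
\]
with $U,U'$ analytic in $(\lambda,\Delta,\zeta)$ and $U(\lambda,0,0)=1$.

Now $\delta(\lambda,\Delta,\Delta\zeta)=\Delta^2\tilde\delta$, where $\tilde\delta$ is analytic and equals $(1+\ell_h)^2+\ell_v^2$ at $\Delta=0$. Separating the terms with and without $\log\Delta$ in each Taylor coefficient, we get $\mathsf f^{\rm r}=-\langle U\rangle/\pi$ and
\[
\mathsf f^{\rm s}(\Delta\zeta)=\frac1{2\pi}\big\langle-U(\lambda,\Delta,\Delta\zeta)\log\tilde\delta+U'(\lambda,\Delta,\Delta\zeta)\big\rangle .\qedhere
\]
\end{proof}

\section{Proof of Theorem A}

Let $\Bbbk\subset\C$ be a countable algebraically closed field containing the masses $\bar m_i$. Let $\F=\bigcup_e\C((\Delta^{1/e}))$ be the field of Puiseux series, which is algebraically closed.

\subsection{A generic point}

We evaluate \eqref{univ} at a point $(\La,A,B)$ with coordinates in $\F$. Take $\La_2,\dots,\La_n\in\C$ and
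\[
\La_1:=\ii\,\frac{\bar m_1}{\bar m_2}\La_2\sqrt{1-\Delta},\qquad\text{so that}\qquad a_1=-(1-\Delta)a_2 .
\]
The factor $\ii$ is what allows us to treat all masses, including equal ones. Change the signs of $u_1$, $\bar u_1$ and the $B_{1j}$. This affects neither \eqref{leaf} nor the symplectic form. By \eqref{sign}, we may then use $(1-\Delta)a_2$ in place of $a_1$ in the first argument of $F$. With this convention, set
\[
(A_{12},B_{12}):=-\frac{\bar m_1\bar m_2}{a_2}(\sa^{\rm r},\sfb^{\rm r}),
\]
and take all the other $A_{ij},B_{ij}$ in $\C$.

We choose the complex constants algebraically independent over $\Bbbk$. By Lemma \ref{indep} with $n=2$, the series $A_{12},B_{12}$ are algebraically independent over $\C(\Delta)$. So \emph{all the coordinates of our point are algebraically independent over $\Bbbk$}. The $\La_i$ and $L_i$ are units of $\cO$. For $(i,j)\ne(1,2)$, the value of $a_i/a_j$ at $\Delta=0$ is transcendental, so it is not a pole of any coefficient of $F$. By Lemmas \ref{chart} and \ref{coll}, it follows that $\cF\in\cO[[z]]$.

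By \eqref{LL}, the quadratic part of $\cF$ has a horizontal block, acting on $u$, and a vertical block, acting on $\{v:\sum\La_iv_i=0\}$. Their traces are opposite, so the eigenvalues $\Omega_1,\dots,\Omega_d$ add up to zero.

\begin{lemma}\label{lin}
The constants can be chosen in such a way that:
\begin{itemize}
\item[\rm(i)] at $\Delta=0$ each block has simple non--zero eigenvalues, so that $\Omega\in\cO^d$;
\item[\rm(ii)] $k\cdot\Omega\notin\Delta^2\cO$ for every $k\in\Bbbk^d$ which is not a multiple of $(1,\dots,1)$;
\item[\rm(iii)] at $\Delta=0$, every horizontal eigenvector has $u_1\ne u_2$ and every vertical one has $v_1\ne v_2$.
\end{itemize}
\end{lemma}

\begin{proof}
As in \cite{F04}, we add one planet at a time.

Let $n=2$. Put $\rho=\La_1/\La_2=\rho_0\sqrt{1-\Delta}$, where $\rho_0$ is purely imaginary. By \eqref{five}, $\beta:=B_{12}/A_{12}=5+O(\Delta^2)$. The horizontal block is
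\[
A_{12}\begin{pmatrix}1/\La_1&-\beta/\La_1\\-\beta/\La_2&1/\La_2\end{pmatrix},\qquad\text{whence}\qquad
\frac{(\Omega_1+\Omega_2)^2}{\Omega_1\Omega_2}=\frac{\rho+2+\rho^{-1}}{1-\beta^2}.
\]
At $\Delta=0$ the determinant is not zero, and this quotient has real part $-1/12$, so it differs from $0$ and $4$. Since $\Omega_3=-\Omega_1-\Omega_2$, this gives (i). The derivative of the quotient at $\Delta=0$ is $(\rho_0-\rho_0^{-1})/48\ne0$. Hence $\Omega_1/\Omega_2$ is not constant modulo $\Delta^2$, which gives (ii). Finally, (iii) holds because $\beta\ne1$ and $\La_1\ne\pm\La_2$ at $\Delta=0$.

Suppose the constants are chosen for $n-1$ planets. Take $\La_n$ transcendental over the field that they generate over $\Bbbk$, and regard $\mathbf A=(A_{jn})_{j<n}$ and $\mathbf B=(B_{jn})_{j<n}$ as small complex parameters. For $\mathbf A=\mathbf B=0$, each block has the old eigenvalues and a simple eigenvalue $0$. The new eigenvectors are $u=(0,\dots,0,1)$ and $v=(1,\dots,1,-L_{n-1}/\La_n)$. So all eigenvalues and eigenvectors are holomorphic in $(\Delta,\mathbf A,\mathbf B)$ near the origin. There are countably many conditions to satisfy, including algebraic independence, and each fails on an analytic set of $(\mathbf A,\mathbf B)$. It suffices to check that none fails identically.

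Put $\Sigma=\sum_jA_{jn}$. To first order, the two new eigenvalues are
\[
\Sigma/\La_n,\qquad-\Sigma\,(1/\La_n+1/L_{n-1}).
\]
This settles (i). If the old components of $k$ are not all equal, (ii) holds at $\mathbf A=\mathbf B=0$. If they are equal we may assume that they vanish, and (ii) follows from $\La_n/L_{n-1}(0)\notin\Bbbk$.

For the old eigenvectors, (iii) holds at $\mathbf A=\mathbf B=0$. For the new ones, move in a direction with $\Sigma=0$. The first variations $u',v'$ of their first $n-1$ components solve
\[
Q_hu'=\mathbf B,\qquad Q_vv'=(L_n/\La_n)\,\mathbf A,
\]
where $Q_h,Q_v$ are the matrices of the old quadratic forms on $\C^{n-1}$. By (i), $Q_h$ is invertible, and $Q_v$ is an isomorphism from $\C^{n-1}$ modulo constant vectors onto $\{\Sigma=0\}$. Hence $u_1'-u_2'$ and $v_1'-v_2'$ can be made non--zero.
\end{proof}

\subsection{The normal form and its derivative}

By (ii), there is a formal symplectic map $\phi$ over $\C((\Delta))$ such that $\cF\circ\phi=N(J)$ to all orders. Since $A_{12},B_{12}$ are algebraically independent over $\C(\Delta)$, there is a derivation $\partial$ of the field $\F$ which vanishes on $\C(\Delta)$ and satisfies
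\[
\partial(A_{12},B_{12})=-\frac{\bar m_1\bar m_2}{a_2}(\sa^{\rm s},\sfb^{\rm s}).
\]
No continuity of $\partial$ is required; derivations are used in this way in \cite{Ax}. We let $\partial$ act on power series coefficient by coefficient.

\begin{lemma}\label{scales}
The series $N(\Delta J)$ and $(\partial N)(\Delta^2J)$ belong to $\cO[[J]]$, and
\[
(\partial N)(\Delta^2J)\equiv c_0+c_1\Phi(\kappa_1J_1,\dots,\kappa_dJ_d)\pmod\Delta
\]
for some complex numbers with $c_1\kappa_1\cdots\kappa_d\ne0$.
\end{lemma}

\begin{proof}
In the coordinates $w$ the two blocks are symmetric matrices. By (i), they are diagonalized by an orthogonal matrix over $\cO$, which we apply to both $w$ and $\bar w$. After that, and omitting the constant term,
\[
\Delta^{-1}\cF(\Delta^{1/2}z)\in\Omega\cdot J+\Delta\,\cO[[z]].
\]
By rotation invariance, only divisors $k\cdot\Omega$ with $\sum k_j=0$ occur. By (ii) they divide $\Delta$ in $\cO$. So each step of the normalization of the rescaled series has its generating function in $\cO[z]$ and preserves the displayed form. Therefore $N(\Delta J)\in\cO[[J]]$, and the terms of degree $2j+1$ of the odd map $\phi$ have coefficients in $\Delta^{-j}\cO$. Consequently $\Delta^{-1}\cZ(\phi(\Delta z))$ has coefficients in $\cO$ and is linear modulo $\Delta$.

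Next, apply $\partial$ to $\cF\circ\phi=N$. The formal vector field $(D\phi)^{-1}\partial\phi$ is symplectic, so it has a Hamiltonian $\chi$, and
\[
\partial N=(\partial\cF)\circ\phi+\{N,\chi\}.
\]
The bracket has zero average over the angles conjugate to $J$. So $\partial N$ is the average of $(\partial\cF)\circ\phi$. The coefficients of $\cZ$ are algebraic over $\C(\Delta)$ and are killed by $\partial$. Hence $\partial\cF=-(\bar m_1\bar m_2/a_2)\,\mathsf f^{\rm s}\circ\cZ$, and Lemma \ref{coll} gives $(\partial N)(\Delta^2J)\in\cO[[J]]$.

Modulo $\Delta$, in the diagonal coordinates,
\[
\ell_h\pm\ii\ell_v=\sum_{k=1}^d\big(c_k^\pm w_ke^{-\ii\lambda}+\tilde c_k^\pm\bar w_ke^{\ii\lambda}\big).
\]
The product $\kappa_k:=c_k^\pm\tilde c_k^\pm$ does not depend on the sign, and it is non--zero by (iii). The average of $\log(1+\ell_h\pm\ii\ell_v)$ is then $\Phi(\kappa_1J_1,\dots,\kappa_dJ_d)$.
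\end{proof}

\subsection{Finiteness of the Milnor numbers}

\begin{proposition}\label{finite}
For every subspace $W\ne0$ of $\F^d$ and every polynomial $q$ over $\F$, the Milnor number over $\F$ of $(N+q)|_W$ is finite.
\end{proposition}

\begin{proof}
Choose a Pl\"ucker coordinate of $W$ of least valuation. Then $W$ is the image of a matrix $\mathsf W$ which contains an identity block of maximal size and whose entries have non--negative valuation. Parametrize $W$ by $J=\Delta^2\mathsf W\eta$ and write
\[
g(\eta)=N(\Delta^2\mathsf W\eta)+\tilde q(\eta).
\]
We may adjust the constant term of the polynomial $\tilde q$ so that $g(0)=0$. Then $\partial g=S-R$, where
\[
S:=(\partial N)(\Delta^2\mathsf W\eta),\qquad R:=-\Delta^2\,\nabla N(\Delta^2\mathsf W\eta)\cdot(\partial\mathsf W)\eta-\partial\tilde q .
\]
Choose $\sigma=\Delta^{1/e}$ so that $\mathsf W,\partial\mathsf W,\tilde q,\partial\tilde q$ are defined over $\C((\sigma))$, and put $\cO'=\C[[\sigma]]$. Let $T=\C((\sigma))\langle\eta\rangle$ be the Tate algebra, consisting of the series whose coefficients tend $\sigma$--adically to zero. By Lemma \ref{scales},
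\[
g,\ R\in T,\qquad S\in\cO'[[\eta]].
\]

\emph{An identity along a critical curve.} Suppose that $\nu(g)=\infty$. The ring $T$ is Noetherian and its completion at the origin is $\C((\sigma))[[\eta]]$. So there is a prime ideal $\mathfrak p$ of $T$ with $(\nabla g)\subset\mathfrak p\subset(\eta)$ and $\dim T/\mathfrak p=1$. Normalizing a branch at the origin, we obtain a non--zero arc $\gamma$, with components in $s\,\F[[s]]$, on which $\mathfrak p$ vanishes. From $\nabla g(\gamma)=0$ we get $g(\gamma)=0$. Applying $\partial$ gives $(\partial g)(\gamma)+\nabla g(\gamma)\cdot\partial\gamma=0$, that is,
\begin{equation}\label{SR}
S(\gamma)=R(\gamma).
\end{equation}

\emph{Algebraic relations.} We use Noether normalization for affinoid algebras \cite[\S6.1.2, \S6.3.4]{BGR}. It provides $x\in\cO'\langle\eta\rangle$ such that $T/\mathfrak p$ is finite over $\C((\sigma))\langle x\rangle$ and every element of $\cO'\langle\eta\rangle$ is integral over $\cO'\langle x\rangle$ modulo $\mathfrak p$. So there are $P_i,P\in\cO'\langle X\rangle[Y]$ with
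\[
P_i(x,\eta_i)\in\mathfrak p,\qquad P(x,R)\in\mathfrak p,
\]
where the $P_i$ are monic in $Y$. Multiplying $P$ by a suitable power of $\sigma$, we arrange that $P\not\equiv0$ modulo $\sigma$. Denote reduction modulo $\sigma$ by a bar. Then $\bar x,\bar P_i,\bar P$ are \emph{polynomials} with complex coefficients.

\emph{Reduction.} Let $\mathfrak q\subset\cO'[[\eta]]$ be the prime ideal of the series vanishing on $\gamma$. It contains the $P_i(x,\eta_i)$, and by \eqref{SR} it contains $P(x,S)$. The chain $\mathfrak q\subsetneq(\eta)\subsetneq(\eta,\sigma)$ shows that $\dim\cO'[[\eta]]/\mathfrak q\ge2$. By Krull's principal ideal theorem, $\dim\C[[\eta]]/\bar{\mathfrak q}\ge1$. Hence $\bar{\mathfrak q}$ vanishes on a non--zero arc $\gamma_0$ with components in $s\,\C[[s]]$.

Put $x_0=\bar x(\gamma_0)$. Since the $\bar P_i$ are monic, the components of $\gamma_0$ are algebraic over $\C(x_0)$. In particular $x_0$ is not constant. Since $\bar P\ne0$, it follows that $\bar S(\gamma_0)$ is also algebraic over $\C(x_0)$. But by Lemma \ref{scales},
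\[
\bar S(\gamma_0)=c_0+c_1\Phi(y),\qquad y_k=\kappa_k(\overline{\mathsf W}\gamma_0)_k,
\]
and $y\ne0$ because $\overline{\mathsf W}$ is injective. This contradicts Proposition \ref{trans}.
\end{proof}

\subsection{Back to the physical parameters}

Let $\mathfrak m=(\eta)$. By Nakayama's lemma, $\nu(g)\le r$ if and only if $(\nabla g)+\mathfrak m^{r+1}$ has codimension at most $r$. This is a Zariski open condition on the $(r+1)$--jet of $g$. The pairs $(W,q)$ with $\deg q\le2$ and $\nu((N+q)|_W)>r$ therefore form a decreasing sequence of closed subsets of an algebraic variety over $\F$. Their intersection is empty by Proposition \ref{finite}. By Noetherianity one of them is empty, and this defines $r\ge1$.

Fix $m\ge2r+1$ and consider the following property of a point $(\La,A,B)$: the series \eqref{univ} is defined up to degree $2m$, its frequencies satisfy \eqref{nonres}, and its normal form satisfies \eqref{milnor} for all $W$ and $q$. This property is expressed by finitely many polynomial conditions over $\Bbbk$, with quantifiers over the square roots in Lemma \ref{chart}, the eigenvectors, $W$ and $q$. By Chevalley's theorem it defines a constructible set over $\Bbbk$, given by the same equations and inequations in every algebraically closed extension of $\Bbbk$.

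We have shown that this set contains a point with algebraically independent coordinates. Hence it contains $\{\mathsf P\ne0\}$ for some non--zero polynomial $\mathsf P$ over $\Bbbk$. By Lemma \ref{indep}, substituting \eqref{phys} in $\mathsf P$ gives a non--zero analytic function on the connected set $\cA$. Let $\cA_m$ be the interior of the set of $\La\in\cA$ where \eqref{nonres} and \eqref{milnor} hold. The first assertion of Theorem A follows.

By homogeneity, $\cA_m$ is invariant under dilations. If $n=2$, fix $\La_2$ so that $\mathsf P$ does not vanish identically in $\alpha=a_1/a_2\in(0,1)$. Near $\alpha=0$ it is meromorphic in $\sqrt\alpha$. Near $\alpha=1$ it is a polynomial in $\log\Delta$ with meromorphic coefficients. Its zeros cannot accumulate at either end, so they are finitely many.

\begin{remark}\label{russ}
Let $k\in\R^d\setminus0$ satisfy $\sum k_j=0$. Choose $\Bbbk$ containing the $k_j$. The same argument, applied to Lemma \ref{lin}(ii) and to all permutations of $k$, shows that $k\cdot\Omega(\La)$ vanishes on no open subset of $\cA$. This recovers a result of \cite{F04}.
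\end{remark}

\subsection{Steepness}

Put $p:=2r$ and $D:=n+d$, and let $\pi_V$ be the orthogonal projection onto a subspace $V$. For $\La_0$ in a compact set $\cK\subset\cA_m$ and $(y,J)\in\R^n\times\R^d$, define
\[
Q_{\La_0}(y,J):=\tfrac12h''(\La_0)y\cdot y+N_m(\La_0,J)-\Omega(\La_0)\cdot J,
\]
with $h$ taken at $\mu=0$.

\begin{lemma}\label{lem:steep}
There is $c>0$ with the following property. Let $0<\xi\le c$. Let $\cH$ be a smooth function on $\{u\in\R^D:|u|\le\xi\}$ whose derivatives of orders $2,\dots,p+2$ differ by at most $c$ from those of some $Q_{\La_0}$, $\La_0\in\cK$. Then, for every subspace $V\ne0$ of $\R^D$,
\begin{equation}\label{steep}
\max_{0\le\eta\le\xi}\ \min_{u\in V,\ |u|=\eta}\big|\pi_V\big(\nabla\cH(u)-\nabla\cH(0)\big)\big|\ge c\,\xi^p .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\nu(Q_{\La_0}|_V)\le r$. Let $V_0=V\cap(\R^n\times0)$, and let $V_1\subset V$ be its orthogonal space for the semi--definite form $h''y\cdot y$. Since $h''$ is definite, $V=V_0\oplus V_1$, and $V_1$ is the graph of a linear map on a subspace $W\subset\R^d$. So $Q_{\La_0}|_V$ is the direct sum of a definite quadratic form on $V_0$ and a function $(N_m+q)|_W$ with $\deg q\le2$. The bound follows from \eqref{milnor}.

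Up to an error $O(\xi^{p+1})$ in \eqref{steep}, we may replace $\cH$ by the sum $Q$ of its Taylor terms of degrees $2,\dots,p+1$. Let $\vartheta$ be the parameter consisting of the coefficients of $Q$ and an orthonormal basis of $V$. Let $G(u;\vartheta)$ be the gradient of $Q|_V$ in that basis. By compactness, it suffices to work near a value $\vartheta_0$ which comes from some $Q_{\La_0}$.

By the Weierstrass preparation theorem, $\C\{u,\vartheta-\vartheta_0\}/(G)$ is generated over $\C\{\vartheta-\vartheta_0\}$ by $r$ elements. By the Cayley--Hamilton theorem, there is a monic polynomial $\chi(\,\cdot\,;\vartheta)$ of degree $r$ with $\chi(u\cdot u;\vartheta)\in(G)$. Thus $|\chi(|u|^2;\vartheta)|\le C|G(u;\vartheta)|$ for real $(u,\vartheta)$ near $(0,\vartheta_0)$. Choose $\eta^2\in[0,\xi^2]$ at distance at least $\xi^2/(2r+2)$ from all the roots of $\chi$. Then $|G|\ge c\,\xi^{2r}$ on the sphere $|u|=\eta$.
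\end{proof}

For $V\perp\nabla\cH(0)$, inequality \eqref{steep} is Nekhoroshev's steepness condition with index $p$. The lemma applies to $\mu^{-1}h+N_m$ in the variables $(\La/\sqrt\mu,J)$, around any point close to $(\La_0,0)$. Taking $V\subset0\times\R^d$ gives the same conclusion for $N_m(\La_0,\cdot)$. The gradients of these functions do not vanish. This completes the proof of Theorem A.\qed

\section{Proof of Theorem B}

Put $\La_0:=\La(0)$. The letters $c,C,s$ denote positive constants independent of $\e$, $\mu$ and $\La_0\in\cK$. We always assume that $\e$ is small and $\mu\le\e^2$.

\subsection{Step 1: Averaging and Birkhoff normalization}\label{sec:step1}

Assume that the inequality in \eqref{mm} holds for $0<|k|\le K_0$, where
\[
K_0=C_0\log\mu^{-1}+K_1\le\mu^{-1/100},\qquad K_1\ge0 .
\]
The divisors then exceed $\mu^{3/10}/2$ on the complex ball of centre $\La_0$ and radius $\varrho=c\mu^{3/10}/K_0$. Theorem \ref{aver} gives a symplectic map which moves $\La$ and $z$ by at most $C\mu^{0.69}$ and transforms $H$ into $h+\mu g(\La,z)+f_*$. The function $g$ is rotation invariant. For $C_0$ large, and using a Cauchy estimate for the second inequality,
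\begin{equation}\label{g}
|g-f_\av|\le C\mu^{0.38},\qquad|\partial_\La g|\le C,\qquad|f_*|\le\mu^{m+3}e^{-cK_1}.
\end{equation}

Since \eqref{nonres} holds at $\La_0$, Birkhoff normalization to degree $2m$ depends analytically on the rotation invariant function to be normalized, near $f_\av(\La_0,\cdot)$. We apply it to $g(\La,\cdot)$ for $|\La-\La_0|<2\sqrt\mu$. By \eqref{g}, the transformation, the normal form $\hat N$ and the remainder $P_1=O(|z|^{2m+2})$ have bounded $\La$--derivatives. Moreover, the first two are $O(\mu^{0.38})$--close to $\phi$ and $N_m(\La_0,\cdot)$. Where $|z|\le C\e$, the new variables therefore satisfy
\begin{equation}\label{close}
|\La^{\rm new}-\La|\le C\mu^{0.69},\qquad|J_j^{\rm new}-\cJ_j|\le C(\e^2\mu^{0.38}+\e\mu^{0.69})\le C\e^2\mu^{0.19}.
\end{equation}
In the slow time $\tau=\mu t$, and with $I=(\La,J)$, the Hamiltonian is
\begin{equation}\label{slow}
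H_0(I)+P,\qquad H_0=\mu^{-1}h(\La)+\hat N(\La,J),\qquad P=P_1(\La,z)+\mu^{-1}f_* .
\end{equation}
We consider it on the complex domain
\begin{equation}\label{dom}
|\La-\La_0|<\sqrt\mu,\qquad|{\rm Im}\,\lambda|<s,\qquad|w_j|,|\bar w_j|<R,
\end{equation}
where $R$ is a fixed multiple of $\e$, so large that initially $|w_j|\le R/10$. As $\e\to0$ we have, for $|J_j|<R^2$,
\begin{equation}\label{hyp}
\partial_J^\beta\big(\hat N-N_m(\La_0,\cdot)\big)=o(1),\qquad\partial_\La\partial_J^\beta\hat N=O(1),\qquad|\beta|\le p+2 .
\end{equation}
We measure perturbations with the norm
\[
\|P\|:=\sup\max\big\{|P|,\ |\partial_\La P|,\ \mu^{-1}|\partial_\lambda P|,\ |\partial_zP|\big\}.
\]
It controls $P$ and its Hamiltonian vector field in the coordinates $(\La/\mu,\lambda,z)$. By construction,
\begin{equation}\label{size}
\|P_1\|\le C\e^{2m+1},\qquad\|\mu^{-1}f_*\|\le C\e^{2m+2}e^{-cK_1}.
\end{equation}

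\subsection{Step 2: Nekhoroshev theory with two time scales}\label{sec:nek}

Write $|I|_\mu:=\max\{|\La|/\mu,|J|\}$.

\begin{proposition}\label{nek}
There is $M$, depending only on $n$ and $p$, with the following property. Let $H_0+P$ be real--analytic on \eqref{dom}, with $H_0$ as in \eqref{slow} and \eqref{hyp}. Suppose that $K\ge\e^{-4}$ and $\|P\|\le K^{-M}$. If $\e$ is small, every motion starting in $|\La-\La_0|\le\sqrt\mu/4$, $|w_j|\le R/8$ satisfies
\[
|I(\tau)-I(0)|_\mu\le K^{-2}\qquad\text{for }|\tau|\le\exp(K^{1/4}).
\]
\end{proposition}

Let $\omega=\nabla H_0$. By \eqref{hyp} and Cauchy's estimate, $\partial_\La^2\hat N=O(\mu^{-1/2})$ for $|\La-\La_0|\le\frac34\sqrt\mu$. In that region, therefore,
\begin{equation}\label{lip}
|\omega(I)-\omega(I')|\le C|I-I'|_\mu .
\end{equation}
In the next two lemmas, $I_*$ is a real point with $|\La_*-\La_0|\le\sqrt\mu/2$ and $0\le J_{*j}<R^2/16$. The subspace $V\subset\R^D$ is spanned by integer vectors of length at most $K$.

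\begin{lemma}\label{conf}
Let $\varsigma\le K^{-p}$. If $|\pi_V\omega|\le\varsigma$ along a continuous path in $I_*+V$ starting at $I_*$, then $|I-I_*|_\mu\le CK^n\varsigma^{1/p}$ along that path.
\end{lemma}

\begin{proof}
Let $\mathsf S(y,J)=(\sqrt\mu\,y,J)$ and $\cH(u)=H_0(I_*+\mathsf Su)$. Since $\mathsf S$ does not increase lengths, the projection of $\nabla\cH$ onto $\mathsf S^{-1}V$ is at most $\varsigma$ along the path. By \eqref{hyp}, Lemma \ref{lem:steep} applies with $\xi=(3\varsigma/c)^{1/p}\ll R^2$. It gives a sphere that the path cannot cross. So $\delta I=I-I_*$ satisfies $|\mathsf S^{-1}\delta I|\le\xi$, and $\nabla\hat N$ varies by $O(\xi)$.

It remains to improve the bound on $\delta\La$. Among the integer vectors spanning $V$, select some whose $\La$--components form a basis of the projection of $V$ to $\R^n$. Cramer's rule then gives $v\in V$ with $\La$--component $\delta\La$ and $|v|\le CK^n|\delta\La|$. By the concavity of $h$,
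\[
c\mu^{-1}|\delta\La|^2\le|v\cdot(\omega(I)-\omega(I_*))|+C\xi|v|\le C\xi|v| .
\]
Hence $|\delta\La|/\mu\le CK^n\xi$.
\end{proof}

\begin{lemma}\label{nf}
Let $K^{-a}\le\varsigma\le1$ and $\rho=\varsigma/K^2$, and let $M$ be large in terms of $a$ and $n$. Suppose that $|k\cdot\omega(I_*)|>\varsigma$ for all $k\in\Z^D\setminus V$ with $|k|\le K$. Consider a motion starting with actions $I_*$, during a time at most $\exp(K^{1/4})$ in which $|I-I_*|_\mu\le\rho/4$. Then there is a continuous path $\tilde I$ in $I_*+V$, starting at $I_*$, such that $|I(\tau)-\tilde I(\tau)|_\mu\le CK^{-M/2}$.
\end{lemma}

\begin{proof}
For $0<\sigma\le1$, let $\|\cdot\|_\sigma$ be the norm on the complex domain
\[
\cD_\sigma=\{|I-I_*|_\mu<\sigma\rho,\quad|{\rm Im}\,\lambda|<\sigma s,\quad|w_j|,|\bar w_j|<\sigma R\}.
\]
In the coordinates $(\La/\mu,\lambda,z)$, the distance from $\cD_{\sigma-\delta}$ to the complement of $\cD_\sigma$ is at least $c\delta\rho$. Cauchy's estimate for the commutator of two vector fields gives, uniformly in $\mu$,
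\begin{equation}\label{br}
\|\{F,G\}\|_{\sigma-\delta}\le C(\delta\rho)^{-1}\|F\|_\sigma\|G\|_\sigma .
\end{equation}
The functions $I$ generate a torus action which preserves $\cD_\sigma$. Let $P=\sum_{k\in\Z^D}P_k$ be the corresponding Fourier expansion. Imaginary angles of size $c\delta$ map $\cD_{\sigma-\delta}$ into $\cD_\sigma$, so
\[
\|P_k\|_{\sigma-\delta}\le Ce^{-c\delta|k|}\|P\|_\sigma .
\]

Let $k\notin V$ and $|k|\le K$. By \eqref{lip}, $|k\cdot\omega|\ge\varsigma/2$ on $\cD_1$. We claim that
\[
\|P_k/(k\cdot\omega)\|_\sigma\le CK\varsigma^{-2}\|P\|_\sigma .
\]
Only the $\La$--derivative of the divisor needs attention. If the first $n$ components of $k$ vanish, this derivative is $O(K)$ by \eqref{hyp}. Otherwise it is $O(K/\mu)$, but in that case $|P_k|\le|\partial_\lambda P_k|\le C\mu\|P\|_\sigma$. The claim follows.

We now make $\lceil K^{1/3}\rceil$ averaging steps, reducing $\sigma$ from $1$ to $1/2$ in equal decrements. At each step the Hamiltonian is $H_0+Z+P$, where $Z$ has harmonics only in $V$; initially $Z=0$. We add to $Z$ the $P_k$ with $k\in V$, $|k|\le K$. We then apply the time--one flow of the solution $\chi$ of
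\[
\{H_0,\chi\}+\sum_{k\notin V,\ |k|\le K}P_k=0 .
\]
By the claim, $\|\chi\|\le K^{a'}\|P\|$, where $a'$ depends only on $a$ and $n$. By \eqref{br} and the Lie series, after increasing $a'$, the new perturbation satisfies
\[
\|P_+\|\le K^{a'}\big(\|Z\|+\|P\|+e^{-cK^{2/3}}\big)\|P\|,\qquad\|Z_+-Z\|\le K^{a'}\|P\|.
\]
For $M$ large we obtain inductively $\|P_+\|\le\|P\|/e$ and $\|Z\|\le2K^{a'-M}$.

At the end, $\|P\|_{1/2}\le K^{-M}\exp(-K^{1/3})$. The total transformation and its inverse are $K^{-M/2}$--close to the identity in the coordinates $(\La/\mu,\lambda,z)$. The given motion lies in the closure of $\cD_{1/4}$, up to a negligible enlargement of $R$, so it stays in $\cD_{1/2}$ in the new coordinates. Since $\{I,Z\}\in V$, we can take $\tilde I=I_*+\int\{I,Z\}\,d\tau$, the integral being computed along the transformed motion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nek}]
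Put $\varsigma_{D+1}=K^{-1}$ and, for $j=D,\dots,0$,
\[
\rho_j=\varsigma_{j+1}/K^2,\qquad\varsigma_j=K^{-D-1}\big(\rho_jK^{-n-1}\big)^p .
\]
These are fixed powers of $K$. Choose $M$ so that Lemma \ref{nf} applies with each $\varsigma_j$ and $K^{-M/2}\le\varsigma_0$. Define
\[
V_j(I):={\rm span}\{k\in\Z^D:\ |k|\le K,\ |k\cdot\omega(I)|\le\varsigma_j\}.
\]
Call \emph{index} of $I$ the least $j\in\{0,\dots,D\}$ such that $\dim V_{j+1}(I)\le j$.

We claim that a motion starting at a point $I_*$ of index $j$ cannot reach $|I-I_*|_\mu=\rho_j/4$, in the allowed time, without meeting a point of smaller index. Suppose it does, and stop at the first such time. Apply Lemma \ref{nf} with $V=V_{j+1}(I_*)$ and $\varsigma=\varsigma_{j+1}$. If $j=0$, then $V=0$ and $\tilde I\equiv I_*$, which is a contradiction.

Let $j\ge1$. At every point $I$ of the motion, \eqref{lip} gives $V_j(I)\subset V$. Since the index of $I$ is at least $j$, we also have $\dim V_j(I)\ge j\ge\dim V$. So $V_j(I)=V$, and Cramer's rule gives $|\pi_V\omega(I)|\le CK^D\varsigma_j$. Hence $|\pi_V\omega|\le K^{D+1}\varsigma_j$ along $\tilde I$. Lemma \ref{conf} now gives $|\tilde I-I_*|_\mu\le C\rho_j/K$, again a contradiction. This proves the claim.

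Whenever the motion meets a point of smaller index, we restart the argument from there. This happens at most $D$ times. So the total displacement is at most $\sum_j\rho_j\le K^{-2}$. In particular, all the points used satisfy the conditions imposed on $I_*$.
\end{proof}

\subsection{Step 3: Exponential times}

Take $K_1=0$ and $K=\e^{-4b}$. Choose $m\ge p+1$ with $2m\ge4bM$; this is possible because $M$ does not depend on $m$. By \eqref{size}, $\|P\|\le K^{-M}$. Proposition \ref{nek} gives $|I(\tau)-I(0)|_\mu\le\e^{8b}$ for $|\tau|\le\exp(\e^{-b})$. Together with \eqref{close}, this proves (i).

\subsection{Step 4: Doubly exponential times}

Take $K_1=\e^{-4\kappa}$, with $\kappa<1/200$. Let $\mathcal R_{\mu,\e}$ be the set of $\La_0\in\cK$ at which one of the following inequalities fails:
\begin{align*}
|k\cdot\nabla h(\La_0)|&>\mu^{3/10}&&\text{for }k\in\Z^n,\ 0<|k|\le K_0,\\
|k\cdot\Omega(\La_0)|&>\e^{1/10}&&\text{for }k\in\Z^d,\ \textstyle\sum k_j=0,\ 0<|k|\le K_1 .
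\end{align*}
By Remark \ref{russ}, the analytic functions $\Omega_j-\Omega_d$, $j<d$, are linearly independent near every point of $\cA_m$. For such functions, the subset of $\cK$ where a unit linear combination is at most $\delta$ in modulus has measure $O(\delta^{\kappa'})$, uniformly, for some $\kappa'>0$ \cite[\S\S17, 18]{R01}. Since $\nabla h$ is a diffeomorphism,
\[
{\rm meas}\,\mathcal R_{\mu,\e}\le C\big(K_0^n\mu^{3/10}+K_1^d\e^{\kappa'/10}\big)\le\e^\kappa
\]
if $\kappa$ is small enough.

Let $\La_0\notin\mathcal R_{\mu,\e}$. After Step 1 we continue the normalization of $\hat N+P_1$, which is rotation invariant and independent of $\lambda$. For $|w_j|,|\bar w_j|<4R$ we have $\partial_J\hat N=\Omega(\La_0)+O(\e^{2/3})$. So all the relevant divisors of order at most $K_1$ exceed $\e^{1/10}/2$ there.

Run the iteration in the proof of Lemma \ref{nf} with $V=0$ and cut--off $K_1$, on the polydiscs $|w_j|,|\bar w_j|<4\sigma R$. Now $\La$ is only a parameter, and its domain need not be reduced. The factor $K^{a'}$ is replaced by a power of $\e^{-1}$ which depends only on $n$. We increase $m$ if necessary. By \eqref{size}, the $\lceil K_1^{1/3}\rceil$ steps then replace $\hat N+P_1$ by $\hat N+Z(\La,J)+P_1'$, with
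\[
\|Z\|\le\e^m,\qquad\|P_1'\|\le\exp(-K_1^{1/3}).
\]
The transformation fixes $\La$ and moves $\lambda$ and $z$ by at most $\e^m$.

If $m>2p+4$, Cauchy's estimate shows that $\hat N+Z$ still satisfies \eqref{hyp}. By \eqref{size}, the whole new perturbation has norm at most $2\exp(-\e^{-4\kappa/3})$. So Proposition \ref{nek} applies with $K=\exp(4\e^{-\kappa})$. Since $m\ge b+2$, its conclusion and \eqref{close} give (ii).\qed

\appendix

\section{Proof of Proposition \ref{trans}}\label{app:phi}

Discarding the $y_k$ which vanish, we may assume that none does. Suppose that the transcendence degree is one. If $d=1$, then $\Phi=\log\frac12(1+\sqrt{1-4y})$, which is not algebraic. So let $d\ge2$.

Adjoin square roots $x_k$ of the $y_k$. We obtain a compact Riemann surface with a point $o$, on which $x_1,\dots,x_d$ and $\Phi(y)$ are meromorphic functions. Each $y_k=x_k^2$ vanishes at $o$, to some order $n_k>0$. Removing finitely many points, we get an algebraic curve $\mathcal C$ which is mapped by $x$ into
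\[
\mathcal U:=\Big\{x\in(\C^*)^d:\ 2\sum_k\pm x_k\ne1\text{ for all choices of signs}\Big\}.
\]
Let $\Gamma=\pi_1(\mathcal C)$, with base point close to $o$. Let $\mathsf N$ be the monodromy around $o$ minus the identity.

\medskip\noindent\emph{The differential system.}
Put $\theta_k=y_k\partial_{y_k}$ and $\theta=\sum\theta_k$, and consider
\begin{equation}\label{FC}
\theta_k^2\psi=y_k\,2\theta(2\theta+1)\psi,\qquad1\le k\le d .
\end{equation}
This is Lauricella's system $F_C$ with parameters $(0,\frac12;1,\dots,1)$, in the variables $4y$. It has rank $2^d$ and no singular point over $\mathcal U$ \cite{HT14}. In the ring $\C[\varepsilon_1,\dots,\varepsilon_d]/(\varepsilon_1^2,\dots,\varepsilon_d^2)$, put $|\varepsilon|=\sum\varepsilon_k$ and
\[
\Psi=\sum_{\beta\in\mathbb N^d}\frac{(2|\varepsilon|)_{2|\beta|}}{\prod_k\big((1+\varepsilon_k)_{\beta_k}\big)^2}\,y^{\beta+\varepsilon},
\]
where $(a)_j=a(a+1)\cdots(a+j-1)$. Direct substitution shows that $\Psi$ solves \eqref{FC} for small $y$. The coefficient of $\prod_{k\in S}\varepsilon_k$ in $\Psi$ starts with $\prod_{k\in S}\log y_k$, so the $2^d$ coefficients are independent. Every solution is therefore $\psi=\ell(\Psi)$ for a unique linear form $\ell$ on the ring. Put $\tp(\psi):=\ell(\varepsilon_1\cdots\varepsilon_d)$.

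The coefficient of $\varepsilon_1$ is $\psi_1=\log y_1-2\Phi$, and
\[
G:=\theta\psi_1=\sum_\beta\frac{(2|\beta|)!}{(\beta!)^2}\,y^\beta .
\]
The operator $\mathsf N$ multiplies $\Psi$ by $\exp(2\pi\ii\sum n_k\varepsilon_k)-1$. We have $\Psi=1+O(\varepsilon)$ and $\theta\Psi=|\varepsilon|G+O(\varepsilon^2)$. Hence every solution satisfies
\begin{equation}\label{N}
\mathsf N^d\psi=c'\tp(\psi),\qquad\mathsf N^{d-1}\theta\psi=c''\tp(\psi)\,G,
\end{equation}
where $c'=(2\pi\ii)^dd!\prod n_k$ and $c''=(2\pi\ii)^{d-1}(d-1)!\sum_k\prod_{j\ne k}n_j$. Both are non--zero.

\medskip\noindent\emph{A solution with $\tp\ne0$.}
For small $x_k>0$, let $\mathcal E(\tau)=2\sum x_k\cosh\tau_k$, and let $\psi^*(y)$ be the volume of $\{\tau\in\R^d:\mathcal E\le1\}$. For any function $\chi$,
\[
(4\theta_k^2-\partial_{\tau_k}^2)\,\chi(\mathcal E)=4y_k\,\chi''(\mathcal E).
\]
Integrating in $\tau$, we see that the volume $\psi^*(y/l^2)$ of $\{\mathcal E\le l\}$ is annihilated by $\theta_k^2-y_k\partial_l^2$. At $l=1$ this says that $\psi^*$ solves \eqref{FC}. When all the $x_k$ equal $x\to0$, we have $\psi^*\sim(2\log x^{-1})^d$. Solutions with $\tp=0$ are $O(|\log x|^{d-1})$. So $\tp(\psi^*)\ne0$.

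\medskip\noindent\emph{Periods.}
Let $E_x(\xi)=1-\sum x_k(\xi_k+\xi_k^{-1})$ on $(\C^*)^d$. For $x\in\mathcal U$ the hypersurface $\{E_x=0\}$ is smooth. The exponents lying on any proper face of the Newton polytope are affinely independent, so $E_x$ is non--degenerate with respect to that polytope. The closures of these hypersurfaces in a suitable toric variety thus form a smooth projective family over $\mathcal U$. Since the origin is interior to the polytope, the residue of $E_x^{-1}\,d\log\xi_1\wedge\dots\wedge d\log\xi_d$ extends to a holomorphic form on each closure. For these two facts see \cite{Kh77,Ba93}.

Let $\mathbb P$ be the space of germs of periods of this form, regarded as functions of $x\in\mathcal U$. It is a quotient of the middle homology of a fibre. By Deligne's theorem \cite[4.2.6]{D71}, the monodromy of a smooth projective family over a smooth connected algebraic variety is semisimple. Applying it to the pull--back of our family to $\mathcal C$, we find that $\mathbb P$ is a semisimple $\Gamma$--module.

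For small $x$, the function $G$ is the mean of $1/E_x$ on the unit torus. Taking the residue in $\xi_d$ shows that $G\in\mathbb P$. Also $-2\theta\psi^*$, the $l$--derivative of the volume, is up to sign the period over the real sphere $\{\xi_k=e^{\tau_k},\ \mathcal E=1\}$. So $\theta\psi^*\in\mathbb P$. Here $\psi^*$ is continued to the base point through small values of $x$, which does not change $\tp(\psi^*)$.

\medskip\noindent\emph{Conclusion.}
Let $\mathbb V$ be the span of $\Gamma\psi_1$. Then $\theta\mathbb V$ is the span of $\Gamma G$, a submodule of $\mathbb P$. Let $\Pi:\mathbb P\to\theta\mathbb V$ be a $\Gamma$--equivariant projection, and write $\Pi\theta\psi^*=\theta\psi$ with $\psi\in\mathbb V$. Applying $\mathsf N^{d-1}$, and using \eqref{N} and $\Pi G=G$, we get $\tp(\psi)=\tp(\psi^*)\ne0$. So $\mathsf N^d\psi$ is a non--zero constant.

On the other hand, $\Phi$ is single--valued on $\mathcal C$. Hence the pull--back to $\mathcal C$ of any element of $\mathbb V$ is a combination of $1$ and $\log y_1-2\Phi$, and is annihilated by $\mathsf N^2$. Since $d\ge2$, this is a contradiction.\qed

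\section{The averaging theorem}

The following is a weak form of the averaging theorem of \cite{BCV03}, restated in \cite[Proposition 1]{CP10}, which extends \cite{Po93} to properly degenerate systems.

\begin{theorem}\label{aver}
Let $h(\La)+\mathsf P(\La,\lambda,z)$ be real--analytic on the complex domain $|\La-\La_0|<\varrho\le1$, $|{\rm Im}\,\lambda|<s$, $|z|<\e_0$. Assume that $|\mathsf P|\le E$ and that $|k\cdot\nabla h|\ge\gamma$ for $0<|k|\le K$ on this domain. There are $c,C>0$, depending only on $s$, $\e_0$ and the dimensions, such that the following holds when $K\ge C$ and $KE\le c\gamma\varrho$. On the domain with radii $c\varrho$, $cs$, $c\e_0$ there is a real--analytic symplectic map, close to the identity, which moves $\La$ and $z$ by at most $CKE/\gamma$ and transforms the Hamiltonian into $h+\mathsf g(\La,z)+f_*$, with
\[
|\mathsf g-\mathsf P_\av|\le\frac{CKE^2}{\gamma\varrho},\qquad|f_*|\le CEe^{-cK}.
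\]
\end{theorem}

The map is a composition of Hamiltonian flows, whose generators are obtained by truncating Fourier series in $\lambda$ and dividing by $\ii k\cdot\nabla h$. These operations preserve invariance under the rotations $(\lambda_i,w)\to(\lambda_i+\vartheta,e^{\ii\vartheta}w)$. This is why the function $g$ in \S\ref{sec:step1} is rotation invariant.

\end{document}
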